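\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\mybox}[1]{\medskip\noindent\fbox{\parbox{0.98\textwidth}{#1}}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Nearly Maximum Flows in Deterministic Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a $(1+\eps)$-approximate maximum flow and minimum cut in an undirected unit-capacity graph with $m$ edges in time $m\eps^{-2}\log^{O(1)}(m/\eps)$. Earlier nearly linear-time algorithms are randomized, and the best earlier deterministic bound is $m^{1+o(1)}$.

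The randomized algorithms begin by building a congestion-approximator. This involves recognizing expanders, for which no deterministic nearly linear-time method is known. We avoid that task with two ideas. The first is a coordinate ascent that runs in nearly linear time on a very poor hierarchy of cuts, one whose quality degrades by a polylogarithmic factor at every level. The ascent also keeps all of its progress when the hierarchy is refined. The second is a \emph{lazy} approximator, which presumes that its clusters are expanders and refines them only when the demands at hand expose a sparse cut.
\end{abstract}

\section{Introduction}
A maximum flow in an undirected graph can be approximated to within $1+\eps$ in nearly linear time, but the known methods for doing so toss coins. Deterministic algorithms pay a further factor $m^{o(1)}$, which exceeds every power of $\log m$. In this paper we remove that factor for graphs with unit capacities.

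The usual plan, due to Sherman~\cite{Sherman}, is to find a small family of cuts that predicts the congestion of \emph{every} demand vector, and then to run a descent method guided by those cuts. We interleave the two stages. Our family of cuts starts out nearly trivial and grows as the computation proceeds. At the end it may still be a terrible predictor for most demands, but it is adequate for those that arose.

Let $G=(V,E)$ be a connected undirected graph with $m$ edges of capacity one. Parallel edges are allowed. For a flow $f\in\R^E$, let $(Bf)_v$ be the net flow out of $v$. A demand vector is a $b\in\R^V$ summing to zero. We write $b_S=\sum_{v\in S}b_v$, and $c_S$ for the number of edges leaving $S$. By the max-flow min-cut theorem,
\[ \opt(b)\;=\;\min_{Bf=b}\|f\|_\infty\;=\;\max_{\emptyset\ne S\subsetneq V} b_S/c_S . \]
Given $b\neq0$ and $0<\eps\le 1/2$, we seek a flow and a cut with
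\begin{equation}\label{goal}
Bf=b,\qquad \|f\|_\infty\le(1+\eps)\,b_S/c_S .
\end{equation}
The $s$--$t$ problem is the case $b=1_s-1_t$. The notation $\Ot$ hides powers of $\log(m/\eps)$. Arithmetic on the entries of $b$ is counted at unit cost; all other numbers have $O(\log(m/\eps))$ bits.

\subsection{History}
For many years the benchmark was the deterministic $\Ot(m\min(m^{1/2},n^{2/3}))$ algorithm of Goldberg and Rao~\cite{GR}. After Christiano \emph{et al.}~\cite{CKMST} brought electrical flows to the problem, Sherman~\cite{Sherman} and Kelner, Lee, Orecchia and Sidford~\cite{KLOS} obtained \eqref{goal} in time $m^{1+o(1)}\eps^{-2}$. Peng~\cite{Peng} combined Sherman's descent with the decomposition of R\"acke, Shah and T\"aubig~\cite{RST} to reach nearly linear time. The dependence on $\eps$ was later lowered to $\eps^{-1}$~\cite{Sherman17}, and the constructions have been simplified and accelerated~\cite{LRW,Vaughn}. The nearly linear-time constructions rest on cut-matching games~\cite{KRV}, whose fast implementations use random vectors.

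Chuzhoy \emph{et al.}~\cite{CGLNPS} gave a deterministic cut-matching game, and with it a deterministic $m^{1+o(1)}$ algorithm for approximate flows. Van den Brand \emph{et al.}~\cite{Brand} achieved the same bound for exact flows by derandomizing~\cite{CKLPPS}. In both, the overhead comes from a recursion that loses a factor at each of its levels. Deterministic nearly linear time has been reached for several problems about distances, such as approximate transshipment~\cite{RGHZL} and shortest paths with negative weights~\cite{HJS}. For maximum flow in sparse unit-capacity graphs we know of no earlier such algorithm, even with a polylogarithmic approximation ratio.

\subsection{Outline}
Fix a large integer constant $C$, and then a constant $\lambda_0$ that is large in terms of $C$. Put
\[ \lambda=\max(\lambda_0,\lceil\log_2 2m\rceil),\qquad \eta=\lambda^{-C},\qquad \beta=2\lambda/\eta,\qquad K=\beta^2,\qquad h=K/\eta . \]
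Let $m_i=m/K^i$, and let $d$ be least with $m_d<1$.

\begin{defn}
A \emph{hierarchy} consists of partitions $P_0,\dots,P_d$ of $V$ into \emph{clusters}, and edge sets $E=E_0\supseteq\dots\supseteq E_d$, such that:
\begin{itemize}
\item $P_0$ is the partition into single vertices, and $P_i$ refines $P_{i+1}$;
\item every edge between two clusters of $P_i$ lies in $E_i$;
\item $|E_i|\le m_i$.
\end{itemize}
\end{defn}
In particular $E_d=\emptyset$ and $P_d=\{V\}$. An edge of $E_i\setminus E_{i+1}$ has \emph{level} $i$. Every edge has two \emph{ports}, one at each end. We write $T_i$ for the set of ports of edges in $E_i$, and $T_i(X)$ for those located at vertices of $X$.

A hierarchy is \emph{refined} by \emph{promoting} edges to the next level and by \emph{splitting} clusters in two. In a split, the part with fewer vertices \emph{moves} to a new cluster and the other part keeps its identity; ties are broken arbitrarily. Thus a vertex moves at most $\lambda$ times in each partition.

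Call $z=(z_0,\dots,z_{d-1})$, with $z_i\in\Z^{T_i}$, \emph{admissible} if $\|z_i\|_\infty\le6\beta$ and $z_i$ sums to zero over $T_i(Z)$ for every $Z\in P_{i+1}$. It stands for the demand vector
\[ b^z_v=\sum_{i<d}\beta^{-i-1}\sum_{p\in T_i(\{v\})}z_i(p). \]

\begin{defn}
A \emph{lazy $\alpha$-approximator} is a data structure that holds a hierarchy and changes it only by refinement. Its user repeatedly edits $z$ so that it is admissible for the current hierarchy, and then calls $\mathtt{Step}$. A call either returns, possibly after refining the hierarchy, or stops with a flow that routes the current $b^z$ with congestion at most $\alpha$.

The structure must stop within $\Ot(m)$ calls and use total time $\Ot(m+N)$. Here $N$ is the total $\ell_1$-norm of the edits, with every entry of $z$ starting at zero.
\end{defn}

Because of the factor $\beta^{-i-1}$, the approximator may lose a factor $\beta$ at every level, or about $\sqrt m$ overall. Our first theorem, proved in section~\ref{ascent}, says that this loss is harmless.

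\begin{theorem}\label{routethm}
Given a deterministic lazy $\alpha$-approximator with $1\le\alpha\le m^{O(1)}$, a flow and a cut satisfying \eqref{goal} can be found deterministically in time $\Ot(m\alpha^2\eps^{-2})$.
\end{theorem}

Two extreme cases show what the hierarchy should look like.

\begin{example}
Let $G$ be a path, let $E_i$ contain every $K^i$-th edge, and let $P_i$ consist of the segments between those edges. A cluster of $P_{i+1}$ has at most $2K$ ports in $T_i$. So every admissible $z$ can be routed with congestion $\sum_i 12K\beta^{-i}=O(K)$.
\end{example}

\begin{example}
Let $G$ have conductance $\phi$, and take $E_1=\emptyset$. Then $|b^z_v|\le6\deg(v)$, so $\opt(b^z)\le6/\phi$.
\end{example}

We do not know how to tell quickly, without randomness, whether we are in the second case. Our construction simply assumes so, and splits a cluster when an attempt to route inside it fails. Splits may be discovered one at a time, each prompted by the response to the last, so we cannot afford to start over after each. Section~\ref{tools} develops three small dynamic structures, and section~\ref{construct} assembles them to prove the following.

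\begin{theorem}\label{constructthm}
There is a deterministic lazy $\alpha$-approximator with $\alpha=\lambda^{O(1)}$.
\end{theorem}

Together, the two theorems give our main result.

\begin{theorem}\label{mainthm}
There is a deterministic algorithm that, given an undirected unit-capacity graph and a demand vector, finds a flow and a cut satisfying \eqref{goal} in time $m\eps^{-2}\log^{O(1)}(m/\eps)$.
\end{theorem}

The proof is self-contained, but several of its ingredients are borrowed. Our hierarchies are uncertified relatives of the expander hierarchy~\cite{GRST}. Deriving edge lengths from a hierarchy appears in weighted push-relabel~\cite{BBST}, and ascent by shifting potentials on one cut at a time appears in~\cite{HJPW}. We also use the entropy potential of~\cite{KKOV}, region growing~\cite{LR}, exponential edge lengths from online routing~\cite{AAFPW}, and a local balancing rule like that of~\cite{KKPS}.

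\section{\label{ascent}Graded Potential}

We first solve a decision problem: given $b$, either route it with congestion $1+\eps$, or find a cut with $b_S\ge(1-\eps)c_S$.

Let $g_0=1/\lceil(\alpha+4)/\eps\rceil$ and $g_i=g_0\beta^{-i}$. By eliminating the leaves of a spanning tree, we can round $b$ to a demand vector in $g_0\Z^V$ and route the difference on the tree with congestion at most $g_0$. This changes each $b_S$ by at most $g_0c_S$. So assume $b\in g_0\Z^V$.

Give an edge of level $i$ the resistance $r_e=K^i$. Define
\[ \psi_e(t)=\max_{|x|\le1}\Big(xt-\frac{r_ex^2}{2}\Big),\qquad \Psi(y)=b^\top y-\sum_{e=uv}\psi_e(y_u-y_v). \]
The point of this choice is that high-level edges are rare. They can have huge resistance while
\begin{equation}\label{totalr}
\sum_e r_e\le\sum_{i<d}K^i m_i= dm .
\end{equation}
A high-level cluster therefore has a very soft boundary, and even a tiny imbalance on it is worth a large gain in $\Psi$.

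\begin{fact}\label{psifact}
We have $\psi_e(0)=0$ and $\psi_e(t)\ge|t|-r_e/2$. The derivative $\psi_e'(t)$ is $t/r_e$ truncated to $[-1,1]$. Increasing $r_e$ does not increase $\psi_e(t)$.
\end{fact}

For the port $p$ of $e=uv$ located at $u$, let $\varphi(p)=\psi'_e(y_u-y_v)$. This describes a flow of congestion at most one. The \emph{residual} of $X\in P_i$ is
\[ \rho(X)=b_X-\sum_{p\in T_i(X)}\varphi(p). \]
It is the derivative of $\Psi$ in the direction $1_X$, since the two ports of an edge inside $X$ cancel.

\mybox{
$\mathtt{Route}(b,\eps)$:
\begin{itemize}
\item Start a lazy approximator, and set $y=0$.
\item Repeat:
\begin{itemize}
\item While some $X\in P_i$ has $|\rho(X)|>g_i|T_i(X)|$, \emph{shift} it: add $\sgn(\rho(X))\,g_iK^i$ to $y$ on $X$. As soon as the sum of $|T_i(X)|$ over all shifts exceeds $dm/g_0^2$, output the best threshold cut of $y$.
\item Update the rounded flow $f$ and the family $z$ (see below).
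\item Call $\mathtt{Step}$. If it stops with a flow $f'$, output $f+g_0f'$.
\end{itemize}
\end{itemize}
}

\begin{lemma}\label{shiftlemma}
A cut output by $\mathtt{Route}$ has $b_S>c_S$. All shifts together take time $\Ot(m/g_0^2)$.
\end{lemma}
\begin{proof}
At most $|T_i(X)|$ edges leave $X\in P_i$, and each has resistance at least $K^i$. A shift of size $s=g_iK^i$ therefore raises $\Psi$ by at least
\[ g_i|T_i(X)|\,s-\frac{|T_i(X)|\,s^2}{2K^i}=\frac{g_i^2K^i}{2}|T_i(X)|=\frac{g_0^2}{2}|T_i(X)| . \]
Initially $\Psi=0$, and by fact~\ref{psifact} refinement never lowers it. So when a cut is output, $\Psi(y)>dm/2$. By \eqref{totalr} and fact~\ref{psifact}, this gives $b^\top y>\sum_{uv}|y_u-y_v|$. The two sides are the integrals over $t$ of $b_S$ and $c_S$ for $S=\{v:y_v>t\}$, so some threshold has $b_S>c_S$.

We store the differences $y_u-y_v$ on the edges, and recover $y$ only at the end. A shift changes at most $|T_i(X)|$ of them, and each enters $O(d)$ residuals. The stopping rule bounds the sum of $|T_i(X)|$ by $dm/g_0^2+2m$. A promotion costs $\Ot(1)$, and a split costs $\Ot(1)$ per edge at a vertex that moves, for $\Ot(m)$ in all.
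\end{proof}

When the shifting pauses, we must express the unrouted demand as an admissible family. To do so we keep one rounded copy of $\varphi$ for each level.

\begin{lemma}\label{roundlemma}
We can maintain vectors $x_i\in g_i\Z^{T_i}$, for $0\le i\le d$, such that at every call to $\mathtt{Step}$,
\begin{equation}\label{xcond}
|x_i(p)-\varphi(p)|\le3g_i\quad(p\in T_i),\qquad \sum_{p\in T_i(X)}x_i(p)=b_X\quad(X\in P_i).
\end{equation}
Both the total $\ell_1$-change of $x_i/g_i$ and the total time are $\Ot(m/g_0^2)$.
\end{lemma}
\begin{proof}
Fix $i$, and call $x_i(p)-\varphi(p)$ the error at $p$. New ports start with $x_i=0$. An update has two phases.

First, at each port that is new or has error exceeding $3g_i$ in absolute value, reset $x_i$ to the multiple of $g_i$ nearest $\varphi$. Second, while the sum over some $T_i(X)$ is less than $b_X$, add $g_i$ at its port of least error. The errors in $X$ then sum to less than $\rho(X)\le g_i|T_i(X)|$, so the least one lies in $[-3g_i,g_i)$. Sums exceeding $b_X$ are treated symmetrically. As $b_X\in g_i\Z$, this establishes \eqref{xcond}. Search trees let us make each alteration in $\Ot(1)$ time.

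Just after $x_i(p)$ is altered, its error is at most $2g_i$ in absolute value. So a reset of an old port is preceded by a movement of $\varphi(p)$ of at least $g_i$, and changes $x_i(p)$ by at most four times that movement. A shift at level $j$ moves $\varphi$ on an edge of $E_i$ by at most
\[ g_jK^j/K^{\max(i,j)}\le g_i , \]
and all shifts together touch edges $\Ot(m/g_0^2)$ times. New ports and promotions contribute $O(dm_i)$ more, and $m_i/g_i\le m/g_0$. This bounds the first phase.

For the second phase, call $\sum_{p\in T_i(X)}x_i(p)-b_X$ the discrepancy of $X$. After the first phase it is at most $4g_i|T_i(X)|$ in absolute value. We use this bound at the first update, and for clusters created since the previous update. The ports of such clusters are new or have moved, so these cases total $O(\lambda m_ig_i)$. If $X$ has kept its identity, its discrepancy is bounded by the first-phase changes in the former cluster, plus the discrepancies of the pieces split from it. Both have already been counted.
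\end{proof}

\begin{proof}[Proof of theorem \ref{routethm}]
For an edge of level $i$ with ports $p,p'$, in a fixed order, let the rounded flow be $f(p)=x_i(p)=-f(p')$. Then $\|f\|_\infty\le1+3g_0$. For $p\in T_i$ put
\[ g_{i+1}z_i(p)=\begin{cases}x_i(p)-x_{i+1}(p)&p\in T_{i+1},\\ x_i(p)-f(p)&p\notin T_{i+1}.\end{cases} \]
By \eqref{xcond}, $z_i$ is integral and bounded by $6\beta$. For $Z\in P_{i+1}$, both $x_i$ and $x_{i+1}$ sum to $b_Z$ over their ports in $Z$. An edge of level $i$ has both or neither of its ports in $Z$, so the terms $f(p)$ cancel. Hence $z$ is admissible.

The sum $\sum_ig_{i+1}z_i(p)$ telescopes to $x_0(p)-f(p)$. Adding over the ports at each vertex gives $g_0b^z=b-Bf$. Thus the output flow routes $b$. Including the initial rounding, its congestion is at most $1+(\alpha+4)g_0\le1+\eps$.

A change of $g_i$ in $x_i$ changes $z$ by $O(\beta)$, and so does a promotion. By lemma~\ref{roundlemma}, $N=\Ot(m/g_0^2)$, so $\mathtt{Route}$ takes time $\Ot(m\alpha^2\eps^{-2})$.

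Finally we search for the scale of $b$. Routing $b$ in a spanning tree gives a flow of some congestion $U$. Its most loaded edge gives a cut with ratio $L\ge U/m$. Solving the decision problem for $b/\sqrt{UL}$ yields a flow and a cut whose gap is at most $\sqrt{U/L}/(1-\eps)$. After $O(\log(m/\eps))$ rounds the gap is $1+O(\eps)$, and we rescale $\eps$.
\end{proof}

\section{\label{tools}Scaffolds, Funnels and Balancers}

All graphs in this section have at most $2m$ nodes. We write $\delta(S)$ for the number of edges leaving $S$. Let $\Delta_0$ be a sufficiently large absolute constant times $\lambda$, and let $\Delta=8\Delta_0$.

\subsection{Scaffolds}
A \emph{scaffold} stands in for an expander. Its edges, called \emph{links}, are added only when somebody exhibits a sparse cut.

A \emph{change} to a scaffold is the insertion of an isolated node, the deletion of a node with its links, or the deletion of one link. The initial nodes count as insertions. Time is divided into \emph{epochs}. An epoch that begins with $n$ nodes ends once more than $n/1000$ further changes have occurred. All links are then dropped, which is not counted as a change, and a new epoch begins.

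A nonempty set $S$ is \emph{thin} if it contains at most half of the nodes and $\delta(S)\le|S|/160$. While a thin set $S$ is being repaired:
\begin{itemize}
\item a \emph{sender} is a remaining node of $S$ that had degree at most $6\Delta_0$ when the repair began;
\item a \emph{receiver} is a node outside $S$ that has received fewer than $\Delta_0$ links in this epoch;
\item a node that has been given a link in this repair is neither.
\end{itemize}

\mybox{
$\mathtt{Repair}(S)$:
\begin{itemize}
\item Repeat until this call has added at least $|S|/20$ links, or has seen at least $|S|/20$ changes, or the epoch ends, or the scaffold is discarded:
\begin{itemize}
\item Take any sender $u$, and ask an outside routine for a link from $u$ to a receiver of the routine's choice. The routine may fail, and it may cause changes.
\end{itemize}
\end{itemize}
}

\begin{lemma}\label{scaffold}
All degrees in a scaffold are less than $\Delta$. At each request there is a sender, and at least a third of the nodes are receivers. The number of links ever added and the sum of $|S|$ over all repairs are both $O(\lambda)$ times the number of changes.
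\end{lemma}
\begin{proof}
A node has degree at most $6\Delta_0+1$ just after it sends, and it receives at most $\Delta_0$ links. So its degree is at most $7\Delta_0+1<\Delta$.

When a repair begins, at most $\Delta_0|S|$ links lie inside $S$, so the degrees in $S$ sum to at most $3\Delta_0|S|$. Hence at least half of $S$ are senders. Before any request, fewer than $|S|/10$ of them have been used or deleted.

Fix a moment in an epoch that began with $n$ nodes, and let $A$ be the number of links added so far in the epoch. Let $S_1,S_2,\dots$ be the sets repaired. Every repair but the last ended by one of the first two rules, so
\begin{equation}\label{sumS}
\sum_t|S_t|\le20(A+n/1000)+n .
\end{equation}
At most $\Delta n/1000$ of the links have been removed. Call the others \emph{surviving}.

Give each node $v$ that has appeared in the epoch a probability distribution $\pi_v$ on those nodes, initially concentrated at $v$. Go through the surviving links $uv$ in order of creation, replacing $\pi_u$ and $\pi_v$ by their average $\bar\pi$. The sum of the entropies, in nats, stays between $0$ and $O(n\lambda)$. An averaging raises it by $\mathrm{KL}(\pi_u\|\bar\pi)+\mathrm{KL}(\pi_v\|\bar\pi)\ge0$. By Pinsker's inequality this is at least $1/4$ if $\pi_u(S)\ge3/4$ and $\pi_v(S)\le1/4$ for some set $S$.

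Consider the start of the repair of $S$. At most $\delta(S)$ earlier surviving links cross $S$, and each carried mass at most $1/2$ across. Thus
\[ \sum_{u\in S}(1-\pi_u(S))=\sum_{v\notin S}\pi_v(S)\le\delta(S)/2 . \]
The links of one repair form a matching. So all but $4\delta(S)\le|S|/40$ of its surviving links gain $1/4$. With \eqref{sumS},
\[ A\le\frac{\Delta n}{1000}+O(n\lambda)+\frac1{40}\sum_t|S_t|\le\frac{\Delta n}{1000}+O(n\lambda)+\frac A2 . \]
By the choice of $\Delta_0$, this gives $A\le\Delta_0n/10$.

Hence at most $n/10$ nodes have received $\Delta_0$ links. There are between $0.999n$ and $1.001n$ nodes. At most $0.501n$ lie in $S$, and at most $0.026n$ others have been linked in the current repair. At least a third are therefore receivers.

Finally, $A$ and \eqref{sumS} are $O(n\lambda)$. Moreover, $n$ is the initial size of the scaffold, or is at most $1001$ times the number of changes in the previous epoch.
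\end{proof}

\subsection{Funnels}
Let $H$ be a graph with degrees at most $\Delta$ and integer edge lengths $1\le\ell_e\le h$. Its nodes are divided into \emph{groups}, and some nodes are marked as \emph{sinks}. An \emph{update} inserts a node, inserts or deletes an edge, or changes one length, mark or group membership. Whenever a query is made, no edge joins two groups.

Give each node the weight $\nu(v)=1+\sum_{e\ni v}\ell_e$. The total weight is at most $4^\lambda$. For a subset $Q$ of a group $\Gamma$, let
\[ \mu(Q)=\min(\nu(Q),\nu(\Gamma\setminus Q)). \]
Put $\gamma=50\lambda/h$. We call $Q$ \emph{sparse} if $\delta(Q)\le\gamma\mu(Q)$ and $1\le|Q|\le100K\mu(Q)$.

\begin{lemma}\label{funnel}
There is a deterministic structure, a \emph{funnel}, that handles updates in amortized time $\Ot(1)$ and answers the following query. The input is a node $u$ in a group of which at least a $1/(100K)$ fraction are sinks. The output is either a simple path of length at most $h$ from $u$ to a sink, in time $\Ot(1)$, or a sparse subset $Q$ of the group, in time $\Ot(|Q|)$.
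\end{lemma}
\begin{proof}
Let $\kappa=200K\Delta h$. We keep heights $s_v\in\{0,\dots,\kappa h\}$, equal to zero at sinks. Define
\[ F_e(t)=\sgn(t)\min\big(\kappa,\max(0,|t|-\kappa\ell_e)\big),\qquad \mathrm{out}(v)=\sum_{e=vw}F_e(s_v-s_w). \]
After each update, apply two rules to non-sinks for as long as possible. If $\mathrm{out}(v)\le0$ and $s_v<\kappa h$, increment $s_v$. If $\mathrm{out}(v)\ge2\Delta$, which forces $s_v>0$, decrement $s_v$.

Each $F_e$ is nondecreasing and $1$-Lipschitz. So either rule lowers
\[ \sum_{e=vw}\int_0^{s_v-s_w}F_e(t)\,dt+\Delta\sum_v(\kappa h-s_v) \]
by at least $\Delta/2$. This quantity is nonnegative, and an update raises it by $\Ot(1)$. That proves the update bound.

Suppose $s_u<\kappa h$. Every non-sink below the maximum height has $\mathrm{out}>0$, and hence has an edge $e$ along which the height drops by more than $\kappa\ell_e$. Following such edges leads from $u$ to a sink within length $h$.

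Suppose instead that $s_u=\kappa h$. For $1\le t\le\kappa h$, let $Q_t$ be the set of nodes of height at least $t$ in the group $\Gamma$ of $u$. It contains $u$ and no sink, so $1\le|Q_t|\le100K\mu(Q_t)$. Call an edge \emph{steep} if $|F_e|=\kappa$ on it. Every edge leaving $Q_t$ carries a nonnegative amount out of $Q_t$, and the total is less than $2\Delta|Q_t|$. So at most $2\Delta|Q_t|/\kappa\le\mu(Q_t)/h$ steep edges leave $Q_t$.

Divide $\{1,\dots,\kappa h\}$ into $5\lambda$ intervals, each of size at least $\kappa h/(10\lambda)$. Both $\nu(Q_t)$ and $\nu(\Gamma\setminus Q_t)$ are monotone in $t$ and lie in $[1,4^\lambda]$. So on some interval $[a,a']$, both vary by a factor of at most two.

An edge leaving $Q_t$ for some $t\in[a,a']$ has one end in $Q_a$ and one end outside $Q_{a'}$. These edges therefore have total length at most $2\mu(Q_t)$, for every $t\in[a,a']$. A non-steep edge leaves at most $2\kappa\ell_e$ of the sets $Q_t$. Averaging over the interval gives a $t$ for which at most $40\lambda\mu(Q_t)/h$ non-steep edges leave $Q_t$. That set is sparse.

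To find a sparse set, keep each group sorted by height, scan it from the top, and stop at the first sparse prefix.
\end{proof}

\subsection{Balancers}
Let $M=12\beta$ and $M'=640M$. A \emph{balancer} runs on a scaffold whose nodes have integer \emph{inputs} $|a_v|\le2M$. It maintains an integer flow of at most $M'$ on each link. The \emph{load} $L_v$ is $a_v$ minus the net flow out of $v$. A node \emph{overflows} if $|L_v|>M$.

We will stack $O(\lambda)$ balancers, feeding the loads of each to the next. It is therefore essential that the first claim below says one unit, rather than $O(1)$.

\begin{lemma}\label{balancer}
A unit change to an input changes the loads by one unit in total. Inserting or deleting a link changes them by at most $2M'$ units. Each of these operations takes time $\Ot(1)$. If the inputs sum to zero and some node overflows, a thin set $S$ can be found in time $\Ot(|S|)$.
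\end{lemma}
\begin{proof}
We maintain the invariant that a link $uv$ with $L_u\ge L_v+2$ carries $M'$ from $u$ to $v$.

When an input rises by one, put a token on its node. While the token's node has a link that is unsaturated toward a node of strictly smaller load, move the token along it and add one to the flow. When the token stops, increment the load there. All links from that node to previously smaller loads are saturated, so the invariant holds. Loads are bounded by $2M+\Delta M'=\Ot(1)$, which bounds the length of the walk. Decreases are symmetric.

To delete a link, return its flow to its two ends as tokens. To insert $uv$ with $L_u\ge L_v$, start with zero flow. While $L_u\ge L_v+2$ and the link is unsaturated, add a unit to it. Process this as a negative token at $u$ and a positive token at $v$, using only the other links. Each round leaves $L_u\ge L_v$, so the invariant holds at the end.

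Now suppose that the inputs, and hence the loads, sum to zero, and that some node overflows. The largest and smallest loads differ by more than $M$. By symmetry, assume that the largest exceeds a median load $L$ by more than $M/2$. For $L<t\le L+M/2+1$, the set $S_t=\{v:L_v\ge t\}$ is nonempty and has at most half of the nodes. Since $M/2>640\Delta\ln(2m)$, some such $t$ has
\[ |S_t\setminus S_{t+1}|\le|S_t|/(640\Delta). \]

Among the links leaving $S_t$, let $k$ have load difference exactly one. Each has an end of load $t$, so $k\le|S_t|/640$. The others are saturated outward. The loads in $S_t$ have a nonnegative sum, so the net flow out of $S_t$ is at most $2M|S_t|$. Thus
\[ M'(\delta(S_t)-2k)\le2M|S_t|, \]
which gives $\delta(S_t)\le|S_t|/160$. To find a thin set, scan the nodes in order of load from both ends alternately, and stop at the first thin prefix.
\end{proof}

\section{\label{construct}Computing Lazy Approximators}

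We now prove theorem~\ref{constructthm}. Initially $P_i=\{V\}$ and $E_i=\emptyset$ for $i\ge1$. Edges will be promoted for three reasons: padding, wear, and splits. We write $A\lesssim A'$ if $A\le\lambda^{c}A'$ for an absolute constant $c$ that does \emph{not} depend on $C$.

\subsection{Padding}
Funnels need many sinks, so we ensure that $T_{i+1}$ is dense in $T_i$. Fix a spanning tree of $G$, and order all ports by the depth-first preorder of their vertices. Let $D=4K$. Whenever $2D+1$ consecutive members of $T_i$ include no member of $T_{i+1}$, promote the edge of the middle one. We apply this rule at the start and after all other promotions. With search trees, this costs $\Ot(1)$ per port inserted in any $T_i$.

\begin{lemma}\label{padding}
Padding promotes at most $|E_i|/(2K)$ edges from level $i$. If $Z\in P_{i+1}$ has $|T_{i+1}(Z)|=t\ge1$, then $|T_i(Z)|\le28Kt$.
\end{lemma}
\begin{proof}
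The members of $T_{i+1}$ cut $T_i$ into runs. Sum, over the runs, the amount by which the length exceeds $D$. A new port raises this sum by at most one. Promotions from level $i$ never raise it, and padding lowers it by at least $D$. So padding occurs at most $2|E_i|/D$ times.

Along the preorder, membership in $Z$ changes only at the two ends of a subtree whose parent edge leaves $Z$. There are at most $c_Z\le t$ such edges, so $Z$ consists of at most $t+1$ intervals. Hence $|T_i(Z)|\le t+2D(2t+1)\le7Dt$.
\end{proof}

\subsection{Links and splits}
Every cluster $X\in P_i$ has a \emph{port scaffold} with node set $T_i(X)$. When $X$ splits, the ports that move are deleted from it and form a new scaffold.

For $i<d$, let $H_i$ be the graph on $T_i$ consisting of the edges of level $i$, each joining its two ports, together with the links of the port scaffolds of $P_i$. Its degrees are at most $\Delta$. Its groups are the sets $T_i(Z)$ for $Z\in P_{i+1}$, and no edge joins two groups.

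A link of $H_0$ joins two ports at the same vertex, so requests for such links are granted at once. A link of $H_{i+1}$ will be backed by a path in $H_i$, which we store. The path continues to describe a walk in $G$ even after its edges have left $H_i$.

To spread these paths out, each edge of $H_i$ has a \emph{wear} $\omega_e$, initially zero, and the length $\ell_e=2^{\lfloor\omega_e\rfloor}$. A \emph{use} is a simple path in $H_i$ of length at most $h$. A \emph{heavy} use adds $\eta$ to the wear of each of its edges, and a \emph{light} use adds $\eta/K$.

Let $\ell^*$ be the largest power of two with $1280\gamma\Delta\ell^*\le1$, so that $h\lesssim\ell^*\le h$. An edge whose length reaches $\ell^*$ is \emph{worn out} and leaves $H_i$. If it is a link, it is deleted from its scaffold. If it is an edge of $G$, it is promoted. Wear therefore never exceeds $\lambda$, and every node has $\nu\le2\Delta\ell^*$.

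On $H_i$ we run a funnel whose sinks are the receivers of the port scaffolds of $P_{i+1}$. Between repairs, every node that has received fewer than $\Delta_0$ links counts as a receiver. A request for a link from $u$ is served by querying this funnel. By lemmas~\ref{scaffold} and~\ref{padding}, at least a $1/(84K)$ fraction of the group are sinks.

If the funnel returns a path, we add a link between its ends and record a heavy use. If it returns a sparse set, we call the following procedure and the request fails.

\mybox{
$\mathtt{Resolve}_i(Q)$, for a sparse $Q\subseteq T_i(Z)$ with $Z\in P_{i+1}$:
\begin{itemize}
\item Let $Y$ be the union of the clusters $X\in P_i$ with more than half of $T_i(X)$ in $Q$.
\item For each $X\in P_i$ with a port in $Q$, let $S_X=T_i(X)\setminus Q$ if $X\subseteq Y$, and $S_X=T_i(X)\cap Q$ otherwise.
\item If $\sum_X|S_X|>320\gamma\mu(Q)$, call $\mathtt{Repair}(S_X)$ for each $S_X$ that is thin in its port scaffold.
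\item Otherwise, split $Z$ into $Y$ and $Z\setminus Y$, and promote the edges of level $i$ between them.
\end{itemize}
}

The repairs may call $\mathtt{Resolve}_{i-1}$, and so on down to level zero. A repair in $X$ splits clusters and adds links only within $X$. The other port scaffolds of $P_i$ can only gain nodes or lose links in the meantime. So the sets awaiting their turn stay thin.

\begin{lemma}\label{resolve}
Let $\mu=\mu(Q)$. If $\mathtt{Resolve}_i(Q)$ repairs, the sets repaired have total size at least $160\gamma\mu$. If it splits, it promotes at most $321\gamma\mu$ edges, and just before the split $T_i(Y)$ and $T_i(Z\setminus Y)$ each have weight at least $\mu/2$.
\end{lemma}
\begin{proof}
The links of the port scaffold of $X$ that leave $S_X$ also leave $Q$. So the sets $S_X$ that are not thin have total size at most $160\delta(Q)\le160\gamma\mu$. This proves the first claim.

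In the other case, $T_i(Y)$ and $Q$ differ in at most $320\gamma\mu$ ports. An edge promoted by the split either leaves $Q$ in $H_i$ or owns one of those ports. Their total weight is at most $320\gamma\mu\cdot2\Delta\ell^*\le\mu/2$.
\end{proof}

In particular both sides of a split are nonempty. They are unions of clusters of $P_i$, so every edge between them was in $E_i$ and is now in $E_{i+1}$.

\begin{lemma}\label{embed}
Take a flow that puts at most one unit on each edge that has ever belonged to $H_i$. Identify ports with their vertices and expand links into their paths recursively. The result is a flow in $G$ with the same demands and congestion at most $\beta^i$.
\end{lemma}
\begin{proof}
An edge of $G$ enters $H_i$ at most once, which settles $i=0$. An edge of $H_{i-1}$ lies in at most $\lambda/\eta=\beta/2$ heavy uses. By induction the congestion is at most $1+(\beta/2)\beta^{i-1}\le\beta^i$.
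\end{proof}

\subsection{Routers}
For each $i<d$ and $Z\in P_{i+1}$ with $T_i(Z)\ne\emptyset$, a \emph{router} is responsible for $z_i$ on $T_i(Z)$. It must cancel positive against negative demand exactly, at cost $\Ot(1)$ per unit of change. A local search cannot do this, since the opposite demand may be anywhere in a large cluster. We gather the demand into ever larger cells instead, balancing at each scale.

A router is initially \emph{unbuilt}. Let $n=|T_i(Z)|$. The router can be built when some component of $H_i$ contains $n'\ge0.9n$ ports of $T_i(Z)$. Call these ports \emph{carriers}. Take a spanning tree of the component, and record a light use of each of its edges, all at once. The router returns to the unbuilt state, discarding everything below, once more than $n/1000$ ports have entered or left $T_i(Z)$. Until then the tree is kept unchanged. A carrier is \emph{present} while it remains in $T_i(Z)$.

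\paragraph{Anchors.} Every other port of $T_i(Z)$ is to be \emph{anchored} by a light use leading to a present carrier. If that carrier leaves, the port must be anchored again. These paths come from a second funnel on $H_i$, whose sinks are the present carriers that have not yet served as anchors. At most $0.101n$ anchorings occur, so more than half of the group are sinks.

\paragraph{Cells.} List the carriers in preorder, and halve the list repeatedly, as evenly as possible. For $0\le j\le J=\lfloor\log_2n'\rfloor$, this gives $2^j$ \emph{cells} of depth $j$, each with at least $n'/2^{j+1}$ carriers. Cells of depth $J$ have at most two. A cell is \emph{alive} while it has a present carrier.

For each $j$ we keep a \emph{cell scaffold} on the live cells of depth $j$. A link is backed by a light use, from a present carrier of the sender to one of a receiver. We run one more funnel on $H_i$ for each $j$, whose sinks are the present carriers in receivers. Failures are passed to $\mathtt{Resolve}_i$ as before.

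These funnels also have enough sinks. At most $n'/900$ carriers have left, so at most $2^j/450$ cells of depth $j$ are dead. By lemma~\ref{scaffold}, at least $0.33\cdot2^j$ cells are receivers at each request. They contain at least $0.16n'$ present carriers, more than a tenth of the group.

\paragraph{Loads.} Each cell scaffold carries a balancer. The input of a cell of depth $J$ is the sum of $z_i$ over its present carriers and the ports anchored to them. This is at most $24\beta=2M$ in absolute value. The input of a shallower cell is the sum of the loads of its live children, each truncated to $[-M,M]$. A cell that dies loses its input and its links, so its load is zero when it is deleted.

A router is \emph{ready} if it is built, every port that needs an anchor has one, and no cell overflows.

\mybox{
$\mathtt{Step}$:
\begin{itemize}
\item If every router is ready, stop with the flow of lemma~\ref{ready}. Otherwise take a router that is not, say for $Z\in P_{i+1}$, and do the first of the following that applies.
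\begin{itemize}
\item If it is unbuilt, build it if possible. If that is impossible, some union $Q$ of components of $H_i$ contains between $0.1$ and $0.9$ of $T_i(Z)$. This set is sparse; call $\mathtt{Resolve}_i(Q)$.
\item If a port lacks an anchor, query the anchor funnel. Anchor the port, or call $\mathtt{Resolve}_i$ on the set returned.
\item Take the greatest depth with an overflow, find a thin set $S$ in its cell scaffold, and call $\mathtt{Repair}(S)$.
\end{itemize}
\end{itemize}
}

In the last case no deeper load is truncated. The inputs at that depth therefore sum to $\sum_{p\in T_i(Z)}z_i(p)=0$, as lemma~\ref{balancer} requires.

\begin{lemma}\label{ready}
If every router is ready, their stored paths and flows yield a routing of $b^z$ in $G$ with congestion $\lambda^{O(1)}$.
\end{lemma}
\begin{proof}
Consider one router. Send the demand of each anchored port along its path, and the flow of each link along its path. What remains is a demand $\tilde z$ on the carriers, present or not, with sum zero. We route it in the tree.

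Let $I$ be a cell of depth $k$, and take its load to be zero if it is dead. Since nothing is truncated, $\tilde z(I)$ equals the load of $I$, minus the flow leaving its carriers on links of depth less than $k$. Each such link belongs to an ancestor of $I$, so $|\tilde z(I)|\le M+k\Delta M'$. Likewise $|\tilde z|\le M+(J+1)\Delta M'$ at a single carrier.

A subtree is an interval of the preorder. It is thus a disjoint union of $O(\lambda)$ cells and at most two single carriers. Hence every tree edge carries $\lambda^{O(1)}$.

So all the routers of level $i$ together route $z_i$ with $\lambda^{O(1)}$ flow per light use. An edge lies in at most $\lambda K/\eta$ light uses. By lemma~\ref{embed}, $\beta^{-i-1}z_i$ is routed in $G$ with congestion $\lambda^{O(1)}$. Now sum over $i$.
\end{proof}

\subsection{Proof of Theorem \ref{constructthm}}
It remains to check that $|E_i|\le m_i$, and to bound the time. The first of these is where the level-by-level loss pays off. We allowed each edge about $1/\eta$ heavy uses, and in return few edges are promoted.

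\begin{lemma}\label{size}
At all times and for all $i$, we have $|E_i|\le m_i$, and at most $m_i$ edges of $H_i$ have worn out. Moreover, the values $\mu(Q)$ of the calls to $\mathtt{Resolve}_i$ that split have sum $\lesssim m_i$.
\end{lemma}
\begin{proof}
We argue by induction over individual promotions and removals of worn edges. Assume the first two bounds hold, at every level, before the current one.

A port enters $T_i$ once and moves at most $\lambda$ times. So the port scaffolds of $P_i$ have seen $O(\lambda m_i)$ changes. By lemma~\ref{scaffold}, they have been given $\lesssim m_i$ links. Consequently $H_i$ has had $\lesssim m_i$ edges and $\lesssim m_{i+1}$ heavy uses.

When a router is built, its $n$ is at most $1001$ times the number of ports that have entered or left since its previous build. For a first build, we count the initial ports as entering. So the sizes of all builds at level $i$ sum to $\lesssim m_i$. A build has at most $2n$ cells, each inserted once and deleted at most once. By lemma~\ref{scaffold} it leads to $O(\lambda n)$ light uses. Hence $H_i$ has had $\lesssim m_i$ light uses.

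Let $\Lambda_i$ be the sum of $2^{\omega_e}$ over all edges that have ever belonged to $H_i$. We have $2^{\omega_e}\le2\ell_e$, and $2^x\le1+x$ on $[0,1]$. So a heavy use raises $\Lambda_i$ by at most $2\eta h=2K$, and a light use raises it by at most $2$. Therefore
\begin{equation}\label{Lambda}
\Lambda_i\lesssim m_i+Km_{i+1}\lesssim m_i .
\end{equation}
The number of worn edges is at most $\Lambda_i/\ell^*\lesssim m_i/h=\eta m_{i+1}$.

For the splits, let $\nu_Z=\nu(T_i(Z))$, and consider the nonnegative potential
\[ \sum_{Z\in P_{i+1}}\nu_Z\log_2\nu_Z . \]
The node weights have increased by at most $2m_i+2\Lambda_i$ in total, and each unit of increase raises the potential by $O(\lambda)$. Decreases do not raise it. A split lowers it by at least the weight of its lighter side, which is at least $\mu(Q)/2$ by lemma~\ref{resolve}. By \eqref{Lambda}, the values $\mu(Q)$ of all splits, including one in progress, sum to $\lesssim m_i$. Splits thus promote $\lesssim\gamma m_i\lesssim\eta m_{i+1}$ edges.

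Adding the padding of lemma~\ref{padding}, and including the current operation,
\[ |E_{i+1}|\le\big(\tfrac12+\lambda^{c}\eta\big)m_{i+1}, \]
and at most $\lambda^c\eta m_{i+1}$ edges of $H_i$ are worn. Here $c$ does not depend on $C$. Choosing $C>c$ completes the induction.
\end{proof}

In particular $E_d$ stays empty, so the connected graph $G$ is never split at level $d$.

\begin{lemma}\label{time}
There are $\Ot(m)$ calls to $\mathtt{Step}$, and the total time is $\Ot(m+N)$.
\end{lemma}
\begin{proof}
Fix $i$. All bounds below hold at every moment, so they also prove that the procedures terminate.

By lemma~\ref{scaffold} and the proof of lemma~\ref{size}, each of the following is $\Ot(m_i)$: the number of links, the number of uses, the total size of the builds, and the total size of the sets repaired. Here we include both the port scaffolds of $P_i$ and the cell scaffolds on $T_i$.

The sum of $\mu(Q)$ over all calls to $\mathtt{Resolve}_i$ is also $\Ot(m_i)$. For calls that split, this is lemma~\ref{size}. For calls that repair, it follows from lemma~\ref{resolve} and the bound on the sets repaired; at most one call is unfinished, and it has $\mu(Q)=\Ot(m_i)$.

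Finding $Q$, whether by a funnel or by a failed build, takes time $\Ot(\mu(Q))$. So does computing the sets $S_X$ and listing the clusters in $Y$. Carrying out a split takes a further $\Ot(1)$ per edge at a vertex that moves, or $\Ot(m)$ in all. Every funnel query ends in a use or in a call to $\mathtt{Resolve}$. Every call to $\mathtt{Step}$ but the last makes a build, a use, a repair, or a call to $\mathtt{Resolve}$. This bounds the number of queries and of steps.

There are $O(\lambda)$ funnels on $H_i$. Each sees $\Ot(m_i)$ updates to nodes, edges, lengths and groups. It remains to count changes of sinks. Receiver status changes $O(1)$ times per link, per change, per node at the start of an epoch, and per member of a repaired set. For port scaffolds this gives $\Ot(m_i)$ updates. For a cell scaffold of depth $j$ it gives $\Ot(2^j)$ changes of status, each affecting $O(n/2^j)$ carriers, so $\Ot(n)$ updates per build. Anchors and departing carriers need $\Ot(n)$ more per build. By lemma~\ref{funnel}, the funnels take time $\Ot(m_i)$.

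The deepest balancers of the level-$i$ routers receive $N+\Ot(m_i)$ units of input change. The second term covers builds, anchorings and departures. Truncation is $1$-Lipschitz. So by lemma~\ref{balancer}, each balancer passes on no more units than it receives, plus $\Ot(1)$ per link inserted or deleted. With $O(\lambda)$ depths, the balancers take time $\Ot(N+m_i)$.

Finally, we write down the flow of lemma~\ref{ready}. We route in each tree by leaf elimination, and then expand the links from the top level down. Each stored path has at most $h$ edges and is traversed once, so this takes time $\Ot(m)$.
\end{proof}

Lemmas~\ref{ready}, \ref{size} and~\ref{time} prove theorem~\ref{constructthm}, and with it theorem~\ref{mainthm}.

\section{Final Remarks}
Integer capacities can be replaced by parallel edges, giving time $\Ot(\eps^{-2}\sum_ec_e)$. This is nearly linear when the average capacity is polylogarithmic. We have not handled arbitrary capacities, which the randomized algorithms do. The difficulty is that many light edges may first become relevant at a high level, whereas \eqref{totalr} needs the number of edges to fall geometrically with the level. Nor have we matched the randomized dependence $\eps^{-1}$, or tried to optimize the logarithmic factors, whose exponent is large.

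The algorithm never proves that any cluster or scaffold is an expander. It therefore gives no deterministic nearly linear-time expander decomposition, and shows instead that approximate maximum flow with unit capacities can do without one. It would be interesting to know whether the same holds for solving Laplacian systems.

\end{document}
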